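\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\epsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\cj}[1]{\operatorname{C}_{#1}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\tm}{\mathbf t}
\newcommand{\nn}[1]{\langle#1\rangle}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}

\begin{document}
\title{Spheres in nilpotent groups equidistribute at all radii}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
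We show that Pansu's asymptotic formula for the volume of balls can be differentiated. In a finitely generated nilpotent group of any class, with any word metric, the sphere of radius $n$ has $(dV+o(1))n^{d-1}$ elements and equidistributes towards the cone measure on the limit shape. There are no exceptional radii. This proves a conjecture of Duchin and Mooney for the Heisenberg group and extends it to all nilpotent groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic open problem on the growth of nilpotent groups is whether individual spheres have an asymptotic size and an asymptotic distribution. Let $\Gamma$ be an infinite nilpotent group with a finite symmetric generating set $S$, and let $B_n$ and $S_n$ be the ball and the sphere of radius $n$. Pansu \cite{Pan} proved that $|B_n|=(V+o(1))n^d$, and that the rescaled balls converge to the unit ball of a Carnot group. This gives no asymptotic formula for $|S_n|$.

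Better error terms for balls do not help directly. The error is $O(n^{d-1})$ in class two \cite{Sto}, and a power is saved in every class \cite{BL,Gia,Bod}; see \cite{CM,Tes} for earlier upper bounds on spheres. But even an error $O(n^{d-1})$ is as large as the sphere itself. Moreover, because of abnormal geodesics, the word metric need not stay at bounded distance from its natural continuous models \cite{BL,Bod}.

The problem was solved for free abelian groups by Duchin, Leli\`evre and Mooney \cite{DLM}, who also point out that the answer is negative for some virtually abelian groups. Duchin and Mooney \cite{DM} treated the Heisenberg group with its standard generators, and conjectured that cone measure is the limit measure for its other generating sets too. The growth series of that group is always rational \cite{DS}, but rationality already fails for the higher Heisenberg groups.

We solve the problem for all nilpotent groups. The notation is explained in Section~\ref{sec:def}.

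\begin{theorem}\label{thm:main}
For every infinite finitely generated nilpotent group and every finite symmetric generating set,
\[
|S_n|=(dV+o(1))\,n^{d-1}\qquad\text{as }n\to\infty .
\]
Moreover, the uniform probability measure on the rescaled sphere $\{x_n:x\in S_n\}$ converges weakly to the cone measure $\mu_\infty$.
\end{theorem}

The proof also describes a typical point of a sphere. Given $k$, for all but $o(n^{d-1})$ points $x\in S_n$ there is $a\in S$ such that $xa^i\in S_{n+i}$ whenever $|i|\le k$.

\subsection{The idea of the argument}
We use throughout a device of Hakavuori and Le Donne \cite{HL}. A small change made far back along a geodesic is amplified by conjugation, so it can move the endpoint a long way at little cost. Errors are then removed one layer of the lower central series at a time.

We first treat annuli of large constant width. A geodesic stays near a subgroup $L$ over a long range of scales, and its endpoint can be moved cheaply along $L$ (Lemma~\ref{lem:hull}). It follows that, near most points of \emph{every} level set, a distance function behaves as if one of the generators were central. This gives an approximate form of Kneser's inequality for parallel sets \cite{Kne}, with errors that are summable over the scales (Proposition~\ref{prop:annuli}).

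The main difficulty is to pass to width one, where no additive error can be tolerated. We take a local limit of the word length around a random point of $S_n$, and obtain a stationary random front. The crucial fact is that this front stays at bounded distance from a hyperplane, along the normal subgroup generated by its efficient generators (Proposition~\ref{prop:bounded}). Otherwise, rescaling would produce a rough, scale-stationary random graph, as in the sceneries of Furstenberg \cite{Fur} and Hochman \cite{Hoc}. Perturbations far back along geodesics force the invariance group of such a graph to be everything. A similar growth of invariance under blow-up is used in \cite{AKL}. Finally, Leibman's polynomial recurrence theorem removes the bounded errors that remain.

\subsection{Definitions}\label{sec:def}
Let $G_\infty$ be the Carnot group associated with the Malcev closure of $\Gamma$ modulo torsion. Identify the two Lie algebras linearly, compatibly with their lower central series, and put $x_n=\delta_{1/n}(\log x)\in G_\infty$. For $b\in S$ let $\bar b$ be the horizontal part of $b$, seen as a left-invariant vector field. Let $d_\infty$ be the Carnot--Carath\'eodory distance from the identity, for the norm whose unit ball is the convex hull of the $\bar b$. By \cite{Pan}, the counting measure on $\{x_n:x\in B_n\}$, with multiplicities and divided by $n^d$, tends to Haar measure on $\{d_\infty\le1\}$, with total mass $V$. The \emph{cone measure} $\mu_\infty$ is the probability measure on $\{d_\infty=1\}$ for which Haar measure is $dV\,r^{d-1}\,\mathrm dr\,\mathrm d\mu_\infty$.

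Most of the work takes place in the free nilpotent Lie group $F$ of step $s\ge2$ with generators $X_b$, $b\in\Sigma$, where $2\le|\Sigma|<\infty$. We identify $F$ with its Lie algebra, so the identity is $0$ and $ty$ is the $t$-th power of $y$. We write $\cj{p}(q)=pqp^{-1}$. Let $y_b$ be the horizontal coordinates of $y$ and let $\ell(y)=\sum_by_b$. Let $\|y\|$ be a Euclidean norm for which the multihomogeneous components are orthogonal. Let $|y|$ be the Carnot--Carath\'eodory norm of the $\ell^1$ norm, with closed balls $B(r)$, dilations $\delta_r$ and homogeneous dimension $Q$. The $X_b$ generate a lattice $\Delta$.

A horizontal curve is \emph{positive} if its controls are nonnegative. The endpoints of positive curves from $0$ form a closed semigroup $W$, whose interior $W^\circ$ is dense in $W$. A \emph{backward curve} is a curve from $0$ whose reversal is positive.

Given a partition $\Sigma=\Theta\sqcup\Xi$ with $\Theta\neq\emptyset$, let $F_\Theta$ and $F_\Xi$ be the connected subgroups generated by the two parts, and let $N$ be the normal closure of $F_\Theta$. Then $F=N\rtimes F_\Xi$. Put $N_0=N\cap\ker\ell$. Let $\Phi_{T,h}$ be the automorphism that multiplies the $\Theta$-generators by $T$ and the $\Xi$-generators by $h$. The group $N$ is a Carnot group with dilations $D_T=\Phi_{T,1}$. We denote by $\nn{\cdot}$ its Carnot--Carath\'eodory norm for $\|\cdot\|$.

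The letters $C$ and $c$ denote large and small positive constants, which may change from line to line.

\section{Preliminary lemmas}

\subsection{Porosity and positive words}
Let $K$ be a dilation-invariant closed subgroup of a Carnot group. A set $Y\subset K$ is \emph{porous on} $[r_1,r_2]$ if, for all $y\in Y$ and $r\in[r_1,r_2]$, the ball of radius $Cr$ about $y$ contains a ball of radius $cr$ that misses $Y$. We use the following standard fact.

\begin{lemma}\label{lem:porous}
The $r_1$-neighbourhood of such a set has relative measure at most $C(r_1/r_2)^c$ in every ball of radius $r_2$.
\end{lemma}
\begin{proof}
We may assume that $Y$ lies in a ball of radius $2r_2$. By Vitali's lemma, the measure of the $r$-neighbourhood of $Y$ drops by a fixed factor when $r\in[r_1,r_2]$ is divided by a large constant. Iterate.
\end{proof}

The next lemma lets us pass from positive curves to words.

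\begin{lemma}\label{lem:fill}
Let $U\subset W^\circ$ be compact. There is $C$ such that, for $T\ge h\ge C$, every element of $\Delta\cap\Phi_{T,h}(U)$ is a word in the $X_b^{\pm1}$ with at most $C$ negative letters. If $T=h$, no negative letter is needed.
\end{lemma}
\begin{proof}
Call a product of positive multiples of generators a polygon. Polygons are dense in $W$, and arbitrarily near $0$ there are open sets of polygons with a fixed number of sides. Hence a compact set $U'\subset W^\circ$ consists of polygons with boundedly many sides. Rounding the sides, we write each $y\in\Phi_{T,h}(U')$ as $we$, where $w$ is a positive word and $\|\Phi_{T,h}^{-1}e\|\le C/h$.

This can be improved. Fix $u_0\in W^\circ$ near $0$, and put $u_i=\Phi_{T,h}\delta_{2^{-i}}u_0$ for $1\le i\le I$, where $2^{-I}h$ is comparable to a large constant. Write $y=y_0u_1\cdots u_I$. Round $y_0$, absorb the error into $u_1$, round the result, and continue. We get
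\begin{equation}\label{eq:round}
y=we,\qquad w\text{ a positive word},\qquad e\in D_{T/h}B(C).
\end{equation}
Take for $U'$ a neighbourhood of $U$. Since $\Delta$ has no free subsemigroup, there is a positive word $w_0$ such that $ew_0$ is positive for all $e\in\Delta\cap B(C)$. If $T=h$, apply \eqref{eq:round} to $yw_0^{-1}$ to conclude.

For the general case, choose finitely many vectors $\cj{\xi}(X_a)$, with $\xi\in\Delta\cap F_\Xi$ and $a\in\Theta$, that span the first layer of $N$. Choose a polygonal curve $\gamma_0$ in $N$, with these directions, on which no nonzero polynomial of degree at most $s$ vanishes. The endpoints of its bounded continuations, with boundedly many sides, contain an open set $U_1\subset N$. We claim that every $y\in\Delta\cap D_\tau(U_1)$, $\tau\ge1$, is a word with $O(1)$ negative letters.

Rounding gives such a word $w$ for which $e=yw^{-1}$ satisfies $D_{1/\tau}e=O(1/\tau)$. Let $N^k$ be the lower central series of $N$, and suppose inductively that $e\in N^k$ and $D_{1/\tau}e=O(\tau^{-k})$. After prefixing $w$ by a bounded element of $\Delta\cap N^k$, we may assume $e\in N^{k+1}$. Let $Z$ run over the $k$-th components of generators of $\Delta\cap N^k$. By the choice of $\gamma_0$, the vectors $\Ad_{\gamma_0(\sigma)}Z-\Ad_{\gamma_0(\sigma')}Z$ span $N^{k+1}$. They form a symmetric union of piecewise polynomial curves through $0$, so $\tau^kD_{1/\tau}e$ is a sum of $O(1)$ of them. Insert the corresponding generators and their inverses at the nearest positions in $w$. The new error lies in $N^{k+1}$, and its image under $D_{1/\tau}$ is $O(\tau^{-k-1})$. After $s$ steps it vanishes, which proves the claim.

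Finally fix $u\in U_1$, put $\tau=C_1T/h$ with $C_1$ large, and apply \eqref{eq:round} to $y(D_\tau u)^{-1}$. Then $y=w\xi y'$, with $\xi\in\Delta\cap F_\Xi$ bounded and $y'\in\Delta\cap D_\tau(U_1)$.
\end{proof}

\subsection{The hull of a geodesic}
Let $F$ act continuously on the right on a second countable locally compact space $\cX$, preserving a Radon measure $\vol$. Let $f\colon\cX\to\R$ be continuous, with $|f(xy)-f(x)|\le|y|$. A \emph{tail of length $R$} at $x$ is a unit speed backward curve $\gamma\colon[0,R]\to F$ with $f(x\gamma(\sigma))=f(x)-\sigma$. Given a tail, put $g(y)=f(xy)-f(x)-\ell(y)$. Then
\begin{equation}\label{eq:g}
g(\gamma(\sigma))=0,\qquad g(yw)\le g(y)\ \ (w\in W),\qquad g(yy')\le g(y)+2|y'|.
\end{equation}
More precisely, along a horizontal curve $g$ increases by at most twice the integral of the negative parts of the controls.

For a connected subgroup $L\subset F$, let $\tilde L$ be the free nilpotent Lie algebra of step $s$ over the Euclidean space $L$, and let $p\colon\tilde L\to L$ be the natural homomorphism. The next lemma contains the layer-by-layer correction of \cite{HL}. Here $M$ is a large parameter, on which $C$ and $c$ do not depend, and $R$ is large in terms of $M$.

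\begin{lemma}\label{lem:hull}
Let $m=3s+7$. For every tail of length $R$ there are scales $\rho=t_0<\dots<t_m\le R$, a partition $\Sigma=\Theta\sqcup\Xi$, a connected subgroup $L\subset N$, and a piecewise smooth curve $\eta$ in $L$ from $0$ with $|\eta(\sigma)^{-1}\gamma(\sigma)|\le C\rho$ on $[0,t_m]$, such that:
\begin{enumerate}
\item[(a)] the $\Xi$-letters have total length at most $\rho$ on $[0,t_m]$, and each $\Theta$-letter has length at least $t_j/|\Sigma|$ on $[0,t_{j+1}]$;
\item[(b)] $g(p(z)\gamma(\sigma))\le1$ if $z\in[\tilde L,\tilde L]$, $\|z\|\le t_7$ and $\sigma\le t_7$;
\item[(c)] $g(Y)\le C\rho$ if $Y\in L$ and $\|Y\|\le t_4$.
\end{enumerate}
The scales satisfy $t_{j+1}\ge t_j^M$ and $\rho\ge R^{c_M}$, and they belong to a list of $C_M$ sequences depending only on $R$ and $M$.
\end{lemma}
\begin{proof}
To an interval $[\rho,T]\subset[1,R]$ attach the set $\Theta=\{b:-\gamma(T)_b>\rho/|\Sigma|\}$, and the least dimension of a connected subgroup $L\subset N$ with $\gamma([0,T])\subset LB(\rho)$. The pair $(|\Theta|,\dim L)$ does not increase lexicographically when the interval shrinks. Start with $[R^{c_M},R]$, cut it into $m$ intervals with equal ratios $\log T/\log\rho$, and pass to one with a smaller pair, as long as this is possible. After boundedly many steps, $[t_0,t_m]$ and all the $[t_j,t_{j+1}]$ have the same pair. This gives the scales, $\Theta$, $L$ and (a). To define $\eta$, choose points of $L$ near $\gamma$ at unit time steps, and join them by translates of one-parameter subgroups. Let $\tilde\eta(\sigma)$ be $\eta(\sigma)$ regarded as an element of degree one in $\tilde L$.

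We claim that, for $1\le j<m$ and $\sigma_0=t_{j-1}$, every $Y\in L$ has a lift of the form
\begin{equation}\label{eq:lever}
\tilde Y=\sum_{l=1}^{C}c_l\big(\tilde\eta(\sigma_l)-\tilde\eta(\sigma_0)\big)+Y',\qquad |c_l|\le \frac{C\|Y\|}{t_j},\qquad \|Y'\|\le t_{j+1}^C\|Y\|,
\end{equation}
with $\sigma_l\in[t_{j-1},t_{j+1}]$ and $Y'$ of degree two. We have $\|\eta\|\le Ct_{j-1}^s$ on $[0,t_{j-1}]$. By duality and Carath\'eodory's theorem, it is therefore enough to exclude a unit functional $\chi$ on $L$ with $|\chi(\eta)|\le ct_j$ on $[0,t_{j+1}]$ and $\|\chi\circ[\cdot,\cdot]\|\le t_{j+1}^{-C_1}$. Suppose that $\chi$ exists. By the \L ojasiewicz inequality on the Grassmannian, $\ker\chi$ is within $Ct_{j+1}^{-cC_1}$ of a subalgebra $L'\subset N$ of the same dimension. If $C_1$ is large, the Baker--Campbell--Hausdorff formula shows that $\eta(\sigma)$ is within distance $C+C|\chi(\eta(\sigma))|$ of $L'$. For small $c$ this gives $\gamma([0,t_{j+1}])\subset L'B(t_j)$, against the minimality of $\dim L$.

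To prove (b), put $\psi_\sigma(z)=g(p(z)\gamma(\sigma))$. By \eqref{eq:g}, $\psi_\sigma(z)$ is nondecreasing in $\sigma$. It changes by $o(1)$ if $z$ is multiplied on the right by $\cj{\tilde\eta(\sigma)}(y)$ with $\rho^C\|y\|=o(1)$. Let $z$ lie in the $i$-th term $\tilde L^i$ of the lower central series, with $i\ge2$ and $\|z\|\le t_{j-1}$. Write $z=\sum[Y_k,Z_k]$, where the $Y_k$ are an orthonormal basis of $L$ and $Z_k\in\tilde L^{i-1}$. Replace each $Y_k$ by its lift \eqref{eq:lever}. This gives $z'$ with $p(z')=p(z)$ and
\[
z'\equiv\sum_{l\ge1}[\tilde\eta(\sigma_l)-\tilde\eta(\sigma_0),y_l]\pmod{\tilde L^{i+1}},\qquad y_l\in\tilde L^{i-1},\quad\|y_l\|\le Ct_{j-1}/t_j,
\]
where $\sigma_0\le\sigma_1\le\cdots$. With $y_0=(y_1^{-1}y_2^{-1}\cdots)^{-1}$, the element
\[
z''=z'\,\cj{\tilde\eta(\sigma_0)}(y_0)\prod_{l\ge1}\cj{\tilde\eta(\sigma_l)}(y_l^{-1})
\]
lies in $\tilde L^{i+1}$ and has norm at most $t_{j+1}^C\le t_{j+2}$. Moreover $\psi_{t_{j-1}}(z)\le\psi_{t_{j+2}}(z'')+o(1)$. Starting from $j=8$, we reach the identity in $s-1$ steps, and (b) follows.

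For (c), take the lift \eqref{eq:lever} with $j=5$. Its part of degree one is $\tilde\eta(t_6)-\int_0^{t_6}\phi\,\mathrm d\tilde\eta$, for a function $0\le\phi\le2$ with boundedly many steps. By Stromquist and Woodall \cite{SW}, given $k$ nonatomic finite measures on an interval and $\alpha\in[0,1]$, some union of at most $k$ intervals carries the fraction $\alpha$ of each of them. Hence the integral is a sum of $O(1)$ increments $\tilde\eta(\sigma_i')-\tilde\eta(\sigma_i)$ with $\sigma_i\le\sigma_i'\le t_6$. Therefore
\[
Y=p(z)\,\eta(t_6)\prod_i\eta(\sigma_i')^{-1}\eta(\sigma_i),\qquad z\in[\tilde L,\tilde L],\quad\|z\|\le t_7 .
\]
Each factor of the product lies in $B(C\rho)\,W\,B(C\rho)$. So (c) follows from (b) and \eqref{eq:g}.
\end{proof}

\subsection{Level sets of distance functions}
The following lemma says that a nearly flat graph is much flatter at most points, if it is monotone along an open cone around a vertical direction.

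\begin{lemma}\label{lem:flat}
Fix $a\in\Sigma$, $z\in[F,F]$ and $\eps_0>0$. There are $\eps_1,\theta,C>0$ with the following property. Let $0<\beta<1/C$ and $\Lambda\ge\beta^{-C}$. Let $E\subset\cX$ be compact, and assume that, whenever $x,xy\in E$ and $|y|\le\Lambda$,
\begin{align}
|y_a|&\le\eps_1|y|+\beta,\label{eq:F}\\
y_a&\ge-\beta r\quad\text{if }y\in\delta_r(zB(\eps_0)),\ 1\le r\le\Lambda.\label{eq:M}
\end{align}
Put $A=\vol(EB(\Lambda))/\Lambda$. Then for each $K\ge1$ we can write $E=E'\cup E''$ with
\[
\vol\big(E'\cdot\{y\in B(1):y_a=0\}\big)\le CK\beta A,\qquad\vol(E'')\le CK^{-\theta}\beta A .
\]
\end{lemma}
\begin{proof}
We use a consequence of Fubini's theorem. Suppose that $x,\ x\cdot tX_a\in Y$ and $|t|\le r'$ imply $|t|\le r$. If $0\le\phi(x)\le\phi'(x\cdot tX_a)$ for all $x$ and $0\le t\le r'$, then
\begin{equation}\label{eq:line}
\int_Y\phi\le\frac r{r'}\int\phi'.
\end{equation}
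Together with \eqref{eq:F}, this gives $\vol(EB(r))\le CrA$ for $1\le r\le\Lambda/4$.

Let $O_r(x)$ be the diameter of $I_r(x)=\{y_a:y\in B(r),\ xy\in E\}$, or $0$ if this set is empty. Choose $C_0$ so that $\zeta=\delta_{C_0r}z$ satisfies $B(r)\zeta B(r)\subset\delta_{C_0r}(zB(\eps_0))$. Since $z\in[F,F]$, we have $|\zeta^j|\le C\sqrt j\,r$. Fix an integer $J$ so large that $\zeta^jB(r)\subset B(J'r)$ for $0\le j<J$, where $J'=J/2$.

If $I_r(x\zeta^j)$ and $I_r(x\zeta^{j+1})$ are both nonempty, then \eqref{eq:M} gives $\min I_r(x\zeta^{j+1})\ge\max I_r(x\zeta^j)-C_0\beta r$. Suppose that $k$ of these $J$ sets are empty. The others form at most $k+1$ runs, so
\[
\sum_{j<J}O_r(x\zeta^j)\le(k+1)\big(O_{J'r}(x)+C\beta r\big).
\]
Take $\theta=1/(J+1)$. H\"older's inequality and the bound $(J-k)^J(k+1)\le J^J$ yield
\[
\frac1J\sum_{j<J}O_r(x\zeta^j)^\theta\le J^{-\theta}O_{J'r}(x)^\theta+C(\beta r)^\theta .
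\]
Iterate this $n$ times, and put $r'=J'^nr$. The resulting average of translates of $O_r^\theta$ vanishes outside $Y=E\cdot\{y\in B(r'):|y_a|\le r\}$. If $3\eps_1J'^n\le1$, then by \eqref{eq:F} we may apply \eqref{eq:line} to $Y$ with the pair $(4r,r')$. For $U(r)=r^{-1-\theta}\int O_r^\theta$ we obtain
\[
U(r)\le16\cdot2^{-n\theta}U(2r')+C_n\beta^\theta A\qquad(1\le r\le\Lambda/C_n).
\]
Fix $n$ with $16\cdot2^{-n\theta}\le\frac12$. Since $U(r)\le CA$ for $1\le r\le\Lambda/4$, iteration gives $U(4)\le C\beta^\theta A$.

Let $E'=\{x\in E:O_3(x)<K\beta\}$ and $E''=E\setminus E'$. The first assertion follows from \eqref{eq:line} with the pair $(K\beta,1)$. With the pair $(2\beta,1)$ we get $\int_EO_3^\theta\le2\beta\int O_4^\theta$, which proves the second.
\end{proof}

Let $N_a$ be the normal closure of $\R X_a$, and put
\[
f_a^t(x)=\max\{f(xy)-\ell(y):y\in N_a\cap B(t)\}\ \ge\ f(x).
\]
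We now show that, at most points of a level set, $f_a^t$ is close to $f$ for some $a$.

\begin{proposition}\label{prop:regular}
There is $c>0$ such that the following holds for large $R$. Let $E\subset f^{-1}[0,1]$ be a Borel set of points that have tails of length $R$ and satisfy $f_a^{R^c}>8$ for all $a$. Then
\[
\vol(E)\le R^{-c}\,\fm,\qquad\text{where }\fm=\sup_{R^c\le T\le R}\vol\{|f|\le T\}/T .
\]
\end{proposition}
\begin{proof}
We may assume that $E$ is compact. Apply Lemma~\ref{lem:hull} at each point. We will sort the points into classes. The inequalities for $g$ that we derive are closed conditions on $x$, so each class may be replaced by its closure. First we may assume that the scales and $\Theta$ are the same for all points, and that $R^c\le\rho$.

\emph{Step 1: porosity.} Put $\tau=t_1$ and $P=\{y\in N_0:\nn y\le\tau\}$. We claim that
\begin{equation}\label{eq:stepB}
\vol(E')\le\rho^C\tau^{-c}\vol(E'P)\qquad\text{for all $\sigma$-compact }E'\subset E.
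\end{equation}
Write $\gamma=\nu\xi$ with $\nu\in N$ and $\xi\in F_\Xi$. The curve $\nu$ is horizontal in $N$, with velocity $-\Ad_\xi u$, where $-u$ is the $\Theta$-part of the velocity of $\gamma$. Cut $[0,\tau]$ at times $\sigma_i$ into $O(\sqrt\tau)$ intervals of length at most $\sqrt\tau$, on each of which $\xi$ has length at most $\rho/\sqrt\tau$. Let $e_i=\eta(\sigma_i)^{-1}\eta(\sigma_{i+1})$ and $v_i=\int_{\sigma_i}^{\sigma_{i+1}}u$. Since $\eta^{-1}\nu\in N\cap B(C\rho)$,
\[
D_{1/\tau}e_i=-\tau^{-1}\Ad_{\xi(\sigma_i)}v_i+O(\rho^C/\tau).
\]
By Carath\'eodory's theorem, $\sum e_i=\sum_{k=1}^nc_ke_{i_k}$, with $n=\dim F+1$, $i_1\le\dots\le i_n$ and $0\le c_k\le C\sqrt\tau$. Part (b) of Lemma~\ref{lem:hull} applies to a lift of $z=(\prod_kc_ke_{i_k})\,\eta(\tau)^{-1}$, so $g(z\gamma(\tau))\le1$. With $w_k=c_kv_{i_k}$ and $\xi_k=\xi(\sigma_{i_k})$ we have $\sum\ell(w_k)\ge\tau/2$ and
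\[
z\gamma(\tau)=y\prod_k\cj{\xi_k}(-w_k)\cdot\xi(\tau),\qquad y\in N,\quad\nn y\le\rho^C\tau^{1-1/(2s)}.
\]
Put $\tau_k=\tau^{1-(n+1-k)/(2s(n+1))}$, and take the first $k\ge1$ with $\ell(w_k)\ge\tau_k$. Let $v=w_k/\ell(w_k)$. Multiplying on the right by a positive element, and absorbing the first $k-1$ factors into $y$, we find $y'\in N$ with
\[
\nn{y'}\le\rho^C\tau_{k-1},\qquad g(y'\xi_k(-rv))\le1\quad(0\le r\le\tau_k).
\]

Let $U\subset N$ be the set of $N$-components of those elements of $W^\circ$ whose $\Xi$-length is less than $1$. It is open and $D_r$-invariant, it meets $\{\ell=1\}$, and right multiplication by its elements raises $g$ by at most $2$. Write $\xi_k=q\xi'$, where $|\xi'|\le1$ and $q$ lies in a fixed subset of $F_\Xi$ of size $\rho^C$. For $u\in U$ we have
\[
y'\xi_k(-rv)\cdot\xi'^{-1}D_r(u)\xi'\cdot\xi_k^{-1}=y'\,\cj qD_r\big(\cj{\xi'}(-v)\,u\big),
\]
and $g\le7$ at this point. Give $N$ the norm $\nn{\cj q^{-1}\cdot}$. For $\rho^C\tau_{k-1}\le r\le\tau_k$, it follows that $g\le7$ on a ball of radius $cr$ whose centre lies in $N_0$ and has norm at most $Cr$. For $a\in\Theta$, the set $N_a\cap B(\rho)$ has diameter at most $\rho^C$. Hence $f_a^\rho(xy)\le8$, and so $xy\notin E$, for all $y\in N_0$ in the ball of half the radius.

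Thus the points with given $q$ and $k$ form a set that is porous on $[\rho^C\tau_{k-1},\tau_k]$ along each $N_0$-orbit. Balls of radius $\tau_k$ for our norm lie in $P$. Averaging Lemma~\ref{lem:porous} over them and summing over $q$ and $k$ gives \eqref{eq:stepB}.

\emph{Step 2: flatness.} For $b\in\Theta$, round $-\gamma(t_3)_b$ to a power $n_b$ of $1+1/\rho$. For $b\in\Xi$ put $n_b=\rho^2$. There are at most $\rho^C$ possibilities, and we restrict to one class. Let $n_a$ be the largest of these numbers. For a small constant $\eps$, define an automorphism $\Psi$ by
\[
\Psi X_a=\rho\sum_{b\in\Theta}n_bX_b=Tv,\qquad\Psi X_b=\eps\rho\,n_b(X_b-X_a)\quad(b\ne a),
\]
where $\ell(v)=1$. Then $\ell(\Psi y)=Ty_a$. We verify the hypotheses of Lemma~\ref{lem:flat} for the action through $\Psi$, with $\beta=\rho^C/T$ and $\Lambda=T^C$.

The sum of the increments $\eta(\sigma)^{-1}\eta(\sigma')$ over unit steps in $[0,t_3]$, divided by $t_3$, is a vector in $L$. It has norm at most $\rho^C$ and horizontal part $-v+o(1)$. Applying Lemma~\ref{lem:hull}(c) to its multiples gives
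\[
f(x\cdot(-rv))\le f(x)-r/2\qquad(\rho^C\le r\le\Lambda T).
\]
Moreover $|\Psi y'|\le C\eps^{1/s}T|y'|$ if $y'_a=0$. Let $x,x\Psi(y)\in E$. By symmetry assume $y_a\le0$, and write $y=(y_aX_a)y'$. The two estimates give $T|y_a|\le\rho^C+C\eps^{1/s}T|y|$, which is \eqref{eq:F} for small $\eps$.

Next consider horizontal curves of duration $1$ with controls $\frac12<u_a<2$ and $|u_b|<1$ for $b\ne a$. Their endpoints contain a ball $X_azB(2\eps_0)$, for some $z\in[F,F]$ and $\eps_0>0$ depending only on $F$. Indeed, generic piecewise constant controls are regular, and the horizontal part can be adjusted at the end. Under $\Psi\delta_r$, the $\Theta$-controls of such a curve become positive and the $\Xi$-controls are at least $-\eps\rho^3r$. On the other hand, $\delta_{1/r}\Psi^{-1}(r\rho\,\eta(t_3))=-X_a+o(1)$, uniformly for $r\ge1$. By Lemma~\ref{lem:hull}(c) we get $g\le C\rho^3r$ on $\Psi\delta_r(zB(\eps_0))$ for $1\le r\le\Lambda$. This implies \eqref{eq:M}.

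In Lemma~\ref{lem:flat} we have $\beta A\le\rho^C\fm$. Also $\Psi^{-1}P\subset\{y\in B(1):y_a=0\}$, because $n_b\ge ct_2$ for $b\in\Theta$. Combining the lemma with \eqref{eq:stepB} and summing over the classes gives
\[
\vol(E)\le\rho^C(\tau^{-c}K+K^{-\theta})\,\fm .
\]
Take $K=\tau^{c/2}$. Since $\tau\ge\rho^M$, the right side is at most $\fm/\rho$ once $M$ is large.
\end{proof}

\subsection{Annuli of constant width}
We return to word metrics.

\begin{proposition}\label{prop:annuli}
Let $\Gamma$ be a finitely generated nilpotent group with a word metric. For finite $A\subset\Gamma$ and $n\ge1$,
\begin{equation}\label{eq:upper}
|AB_n\setminus AB_{n-1}|\le C|AB_{2n}|/n .
\end{equation}
Moreover, for all $k\ge1$,
\begin{equation}\label{eq:annuli}
\limsup_{n\to\infty}n^{1-d}\sum_{|j|\le k}|S_{n+j}|\le(2k+Ck^{1-c})\,dV .
\end{equation}
\end{proposition}
\begin{proof}
First stay in the setting of Proposition~\ref{prop:regular}. Put $t=R^c$, let $\sqrt t\le k\le3\sqrt t$, and assume that all points of $f^{-1}(0,k]$ have tails of length $R$. Let $\fm$ be the supremum of $\vol f^{-1}(I)/|I|$ over the intervals $I\subset[-2R,2R]$ with $|I|\ge2k$. We claim that
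\begin{equation}\label{eq:kneser}
\vol f^{-1}(0,k]\le(1+Ct^{-1/2})\,k\,\fm .
\end{equation}
Put $k'=k+8$. Outside a set of volume $Ck\fm/t$, every $x\in f^{-1}(0,k]$ satisfies $f_a^t(x)\le k'$ for some $a$. Order $\Sigma$. For $j\le t/(2k')$, let $a_j(x)$ be the first $a$ with $f_a^{2jk'}(x)\le k'$. It is nondecreasing in $j$. So for some $j$, the set $Y$ where $a_{j-1}=a_{j+1}$ contains all but a fraction $Ct^{-1/2}$ of these points.

Send $x\in Y$ to $x'=x\cdot(-k'X_a)$, where $a=a_j(x)$. Then $f_a^{2jk'}(x')\le0$, so $-k'<f(x')\le0$. Conversely, if $f_b^{2jk'}(x')\le0$, then $f_b^{2(j-1)k'}(x)\le k'$ because $N_b$ is normal, and so $b\ge a$. Thus $x'$ determines $a$, and the map is injective and preserves volume. Hence $2\vol(Y)\le\vol f^{-1}(-k',k]$, which proves \eqref{eq:kneser}.

Now take $\Sigma=S$, and let $\pi\colon\Delta\to\Gamma$ be the natural surjection, for $s$ at least the class of $\Gamma$. Let $\cX=\ker\pi\backslash F$, with the quotient distance, and let $\Delta$ have covolume one. Using a bounded fundamental domain, extend the word distance from $A$ to a function $\phi$ on $\cX$. By \cite{BL}, the word length of $y\in\Delta$ is at most $|y|+C|y|^{1-\alpha}$, for some $\alpha\in(0,1)$. Hence, for $r_0\ge0$,
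\begin{equation}\label{eq:compare}
\operatorname{dist}(x,\{\phi\le r_0\})=r+O\big((1+r)^{1-\alpha}\big),\qquad r=(\phi(x)-r_0)_+ .
\end{equation}
The left side has tails, if we let $\cX$ be acted upon by the free group whose generators are all the $\pm X_b$.

Let $\fm(k,w)$ be the supremum of $\vol\phi^{-1}(I)/|I|$ over the intervals $I\subset[n-w,n+w]$ with $|I|\ge k$. It suffices to use those with $|I|\le2k$. For $C\le k\le n/C$ and $w\le n/4$, put $R=\min(k^{\alpha/4},\sqrt{n/k})$ and $t=R^c$. Take $u=k/\sqrt t$ as the unit of length, and $r_0=\inf I-4Ru$. For $r\le8Ru$, the error in \eqref{eq:compare} is less than $u$. So \eqref{eq:kneser}, applied to $I$ enlarged by $u$ at both ends, gives
\[
\fm(k,w)\le(1+CR^{-c})\,\fm(2k,w+4\sqrt{nk}).
\]
The errors are summable over dyadic values of $k$. Therefore, for small $\eps$ and $C\le k\le\eps n$,
\[
\fm(k,k)\le(1+Ck^{-c}+C\eps^c)\,\fm(\eps n,C\sqrt\eps\,n).
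\]
With $k$ and $\eps$ fixed this proves \eqref{eq:upper}. If $A$ is a point, Pansu's theorem bounds the last factor by $(1+C\sqrt\eps+o(1))\,dVn^{d-1}$. Letting $n\to\infty$ and then $\eps\to0$ gives \eqref{eq:annuli}.
\end{proof}

\section{The main result}

\subsection{Reduction to stationary fronts}
Keep $\Sigma=S$ and $\pi\colon\Delta\to\Gamma$. Let $\Omega$ be the space of functions $\omega\colon\Delta\to\Z$ that are $1$-Lipschitz for the word metric, and such that every $y$ has a letter $b$ with $\omega(yX_b^{-1})=\omega(y)-1$. Repeating such steps gives a \emph{descending ray} from $y$. The \emph{front} of $\omega$ is the set $\{\omega=0\}$. The group $\Delta$ acts by $(\omega\cdot y)(z)=\omega(yz)$, and the sets $\Omega_j=\{\omega:\omega(0)=j\}$ are compact. Applying \eqref{eq:upper} in the group $\Delta$ to a bounded part of a sublevel set gives
\begin{equation}\label{eq:ahlfors}
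\#\{y\in\Delta\cap B(r):\omega(y)=j\}\le Cr^{Q-1}\qquad(r\ge1).
\end{equation}

Let $\mu$ be an invariant measure on $\Omega$ with $m_j=\mu(\Omega_j)<\infty$ for all $j$. Its \emph{flux}
\[
\phi_\mu(y)=\int\big(1_{\omega(0)\le j}-1_{\omega(y)\le j}\big)\,\mathrm d\mu(\omega)
\]
is a homomorphism $\Delta\to\R$ and does not depend on $j$, by invariance. Put $m=\max_b\phi_\mu(X_b)$. Then $m\le m_j$ for all $j$. Theorem~\ref{thm:main} follows from the next result.

\begin{theorem}\label{thm:front}
If $\mu$ is ergodic and $\sum_{|j|\le k}(m_j-m)=O(k^{1-c})$, then there is $a\in\Sigma$ with $\omega(X_a^{-1})=\omega(0)-1$ for almost every $\omega$. In particular, $m_j=m$ for all $j$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $x\in\Gamma$, put mass $n^{1-d}$ on the function $y\mapsto|x\pi(y)|_S-n$. By \eqref{eq:annuli}, every sequence of radii has a subsequence along which these measures converge to an invariant measure $\mu$ on $\Omega$, and $m_j=\lim n^{1-d}|S_{n+j}|$.

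Let $\psi_b\ge0$ be smooth functions on $G_\infty$ with $\sum\psi_b\le1$. Using the weights $\psi_b(x_n)$, we get invariant limits $\mu_b$ with $\sum\mu_b\le\mu$. Summation by parts, Pansu's theorem and homogeneity give
\begin{equation}\label{eq:flux}
\phi_{\mu_b}(X_b)=\lim n^{1-d}\sum_{x\in B_n}\big(\psi_b(x_n)-\psi_b((xb^{-1})_n)\big)
=\int_{d_\infty\le1}\bar b\psi_b=dV\!\int\psi_b\;\bar bd_\infty\,\mathrm d\mu_\infty .
\end{equation}
At the points of Pansu differentiability of $d_\infty$ we have $\max_b\bar bd_\infty=1$. So the sum of \eqref{eq:flux} over $b$ can be made arbitrarily close to $dV$.

Decompose $\mu$ into ergodic components $\mu^\alpha$. The densities $\mathrm d\mu_b/\mathrm d\mu$ are invariant, hence $\int m^\alpha\,\mathrm d\alpha\ge dV$. By \eqref{eq:annuli},
\[
\int\sum_{|j|\le k}(m_j^\alpha-m^\alpha)\,\mathrm d\alpha\le Ck^{1-c}.
\]
By the Borel--Cantelli lemma, Theorem~\ref{thm:front} applies to almost every component. So $m_j$ is independent of $j$ and at least $dV$. By \eqref{eq:annuli} it equals $dV$, which is the first assertion.

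Finally $\phi_{\mu_b}(X_b)\le\mu_b(\Omega_0)$. By \eqref{eq:flux}, every weak limit of $n^{1-d}$ times the counting measure on the rescaled spheres dominates $dV\mu_\infty$. The masses agree, so the measures do.
\end{proof}

\subsection{The slope of a front}
From now on $\mu\ne0$ is as in Theorem~\ref{thm:front}, and constants may depend on it. By invariance and \eqref{eq:ahlfors}, $m_jr^Q\le Cr^{Q-1}\sum_{|i-j|\le Cr}m_i$. Hence $m_j\le Cm$, and $m>0$. Extend $\lambda=\phi_\mu/m$ to a homomorphism on $F$, and let
\[
\Theta=\{b:\lambda(X_b)=1\},\qquad\tm(y)=\sum_{b\in\Theta}y_b,\qquad H=\ker\tm,\qquad\df=\ell-\lambda .
\]
Fix $a\in\Theta$, and $\kappa>0$ with $\df(X_b)\ge5\kappa$ for all $b\in\Xi$. A \emph{line} is a set $y\{X_a^k:k\in\Z\}$. Statements proved for $\Omega_0$ hold for each $\Omega_j$, after subtracting $j$.

\begin{lemma}\label{lem:slope}
For almost every $\omega\in\Omega_0$:
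\begin{enumerate}
\item[(i)] for large $r$, $|\omega(y\nu)-\omega(y)-\ell(\nu)|\le r^{1-c}$ whenever $y,\nu\in\Delta\cap B(r)$ and $\nu\in N$;
\item[(ii)] $\omega(y)=\lambda(y)+o(|y|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $b\in\Theta$. The condition $\omega(X_b)\ne\omega(0)+1$ has measure at most $m_j-m$ in $\Omega_j$. By invariance, \eqref{eq:ahlfors} and Borel--Cantelli, almost surely only $O(r^{Q-c})$ points $y\in\Delta\cap B(r)$ have $\omega(yX_b)\ne\omega(y)+1$. So for $|k|\le r$, the quantity $|\omega(yX_b^k)-\omega(y)-k|$ has mean $O(r^{1-c})$ over $y\in\Delta\cap B(r)$. It changes by at most $C\eps^{1/s}r$ when $y$ moves by $\eps r\ge1$. Hence it is $O(r^{1-c})$ for every $y$, with a smaller $c$. The same holds for all $y\in B(r)$ and real $k$, if $\omega$ is extended to $F$ by nearest lattice points.

An element of $N\cap B(r)$ lies in $\Phi_{T,h}(N\cap B(C))$, where $h=r^{1-\eps}$ and $T=r^{1+s\eps}$. So it is a product of $O(1)$ elements $\cj\xi(kX_b)$ with $b\in\Theta$, $|\xi|\le Ch$ and $|k|\le CT$. For small $\eps$ this proves (i).

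For a test function $\psi$ on $F$ and $\chi\in L^1(\mu)$, put
\[
A_r\chi(\omega)=r^{1-Q}\sum_{y\in\Delta}\psi(\delta_{1/r}y)\,\chi(\omega\cdot y).
\]
Vitali's lemma and \eqref{eq:ahlfors}, applied in large balls of $\Delta$ and integrated over $\omega$, give $\mu\{\omega\in\Omega_0:\sup_{r\ge1}|A_r\chi|>\eps\}\le C\|\chi\|_1/\eps$. If $\chi$ is the coboundary of a bounded function supported on finitely many $\Omega_j$, then $A_r\chi=O(1/r)$. By ergodicity, these coboundaries span a dense subspace of the functions with integral zero. So $A_r\chi\to0$ almost everywhere on $\Omega_0$ whenever $\int\chi=0$.

Apply this to $\chi_b-\lambda(X_b)\chi_a$, where $\chi_b=1_{\omega(0)\le0}-1_{\omega(X_b)\le0}$. Let $f$ be a locally uniform limit of functions $\omega(\delta_r\,\cdot)/r$ with $r\to\infty$. By (i), $f(\nu\xi)=\ell(\nu)+f(\xi)$ for $\nu\in N$ and $\xi\in F_\Xi$. Summation by parts gives $(X_b-\lambda(X_b)X_a)1_{f\le0}=0$ in the sense of distributions. Thus $X_bf=\lambda(X_b)$ for all $b$, and $f=\lambda$.
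\end{proof}

\subsection{Fronts stay near a hyperplane}
The next proposition is the core of the proof. Let
\[
\Pi(T,h)=\Phi_{T,h}\{\nu\xi:\nu\in N,\ \xi\in F_\Xi,\ \nn\nu\le1,\ |\xi|\le1\}.
\]
For a point $x$ of the front, let $T_j(x)$ be the supremum of the powers of two $T$ such that $\lambda$ oscillates by at most $\kappa2^j$ on the part of the front in $x\Pi(T,2^j)$.

\begin{proposition}\label{prop:bounded}
For almost every $\omega\in\Omega_0$, we have $T_j(0)=\infty$ for all large $j$.
\end{proposition}

\begin{proof}
Suppose not. Then there is a set $E\subset\Omega_0$ of positive measure on which Lemma~\ref{lem:slope} holds uniformly and $T_{j_0}(0)$ is bounded, where $j_0$ is as large as we wish in terms of the uniform rates. By part (ii) of that lemma, $T_j(0)/2^j\to\infty$ uniformly on $E$. By parts (i) and (ii) together, $T_n(0)\ge R=2^{\lfloor(1+c)n\rfloor}$ on $E$ for large $n$.

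Fix a large $n$, and replace each $T_j$ by $\min(T_j,R)$. Since $\sum_{|j|\le CR}m_j\le CR$, invariance provides an $\omega$ for which $E_n=\{x\in\Delta\cap B(R):\omega\cdot x\in E\}$ has at least $cR^{Q-1}$ elements. A line contains at most $C$ points of $E_n$.

\emph{Step 1: holes.} Let $x_0\in E_n$, $j_0<j\le n$, $h=2^j$ and $T=T_j(x_0)$. Let $y$ be a point of the front in $x_0\Pi(T/2,2h/3)$, and let $\eps$ be a small constant. We claim that a descending ray from $y$ uses fewer than $h/4$ letters of $\Xi$ before it has used $\eps T$ letters of $\Theta$. Otherwise, stop the ray at its $(h/4)$-th letter of $\Xi$, and follow the line forward until it meets the front. By Lemma~\ref{lem:slope}(ii) this happens inside $x_0\Pi(T,h)$. At that point $\lambda\ge\lambda(y)+5\kappa h/4$, which contradicts the definition of $T$.

Let $h\le\tau\le\eps T$ be an integer. Follow the ray for $\tau$ letters of $\Theta$, and then undo its $\Xi$-component by a positive word. We get $\nu\in\Delta\cap N$ with $\omega(y\nu)\le\ell(\nu)=-\tau$ and $\nn{\Phi_{\tau,h}^{-1}\nu}\le C$. Apply Lemma~\ref{lem:fill} to a neighbourhood of a point $u_0\in W^\circ$ with $\tm(u_0)=1$ and small $\Xi$-length, and then undo the $\Xi$-component of $\Phi_{\tau,h}u_0$. This proves the following. For every $\eps_1>0$ there are $\eps_2>0$, depending only on $\eps_1$, and $\zeta\in N_0$ with $\nn\zeta\le C$, such that
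\begin{equation}\label{eq:hole}
\lambda\ge\lambda(y)-\eps_1h\quad\text{on the part of the front in }y\,\Phi_{\tau,h}(\zeta)\,\Pi(\eps_2\tau,\eps_2h).
\end{equation}
We call the last box a \emph{hole} of $y$ at scale $\tau$.

\emph{Step 2: halving the height.} Let $\mathcal N$ be the number of lines that meet $\Pi(T,h)$. For a small constant $c_0$, we claim that
\begin{equation}\label{eq:halve}
\#\{x\in E_n\cap x_0\Pi(c_0T,c_0h):T_{j-1}(x)<2^{-k}T\}\le C2^{-ck}\mathcal N .
\end{equation}
We may assume that $k$ is large. Each such $x$ has a witness on the front,
\[
x'=x\nu'\xi'\in x\Pi(2^{-k}T,h/2),\qquad|\lambda(x')-\lambda(x)|>\kappa h/4 .
\]
Take $\eps_1=\kappa/100$. In each coset of $N$, sort the points $x$ into $O(1)$ classes according to $\lambda(x)$ up to $\eps_1h$, the element $\xi'$ up to $\eps_2h/10$, and the sign of $\lambda(x')-\lambda(x)$. By Lemma~\ref{lem:slope}(ii), the line through $x\xi'$ meets the front, within distance $Ch$, at a point $x''$ with $\lambda(x'')=\lambda(x)+o(h)$.

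If the sign is positive, \eqref{eq:hole} shows that a hole of $x'$ contains no point $z''$ with $z$ in the class of $x$. If it is negative, a hole of $x''$ contains no such point $z'$. Project the class along lines to a coset of $N_0$; points move by $O(h)$, and $h\le2^{-k}T$. In either case the projection is porous on $[C2^{-k}T,\eps T]$ for the norm $\nn{\Phi_{1,h}^{-1}\cdot}$. Lemma~\ref{lem:porous} gives \eqref{eq:halve}.

For each $j$, Vitali's argument gives points $x_i\in E_n$ such that the boxes $x_i\Pi(cT_j(x_i),ch)$ are disjoint, and every $x\in E_n$ lies in $x_i\Pi(c_0T_j(x_i),c_0h)$ for some $i=i(x)$ with $T_j(x_i)\ge T_j(x)$. The $i$-th disjoint box contains at least $c\mathcal N_i$ points of the front. By \eqref{eq:ahlfors}, $\sum\mathcal N_i\le C|E_n|$. So, for $x$ uniform in $E_n$,
\begin{equation}\label{eq:tails}
\mathbb P\big(T_{j-1}(x)<2^{-k}T_j(x_{i(x)})\big)\le C2^{-ck}.
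\end{equation}

\emph{Step 3: a scale-stationary limit.} Consider the closed set
\[
\cG(x,j)=\big\{\big(\Phi_{T_j(x),2^j}^{-1}(z),\,-2^{-j}\lambda(z)\big):\omega(xz)=0\big\}\subset F\times\R,
\]
and put $\alpha(x,j)=\log_2(T_j(x)/T_{j-1}(x))$. Choose $x\in E_n$ and $j\in(j_0,n]$ uniformly at random. By \eqref{eq:tails}, the positive part of $\alpha$ has exponential tails. The mean of $\alpha$ is at least $1+c-o(1)$, by telescoping. Hence $\alpha$ is tight, and so is $T_j(x_{i(x)})/T_j(x)$.

Give closed sets the topology of local Hausdorff convergence. Along a subsequence of $n$, the sequences $(\cG(x,j-l),\alpha(x,j-l))_{l\ge0}$ converge in law to a stationary sequence $(\cG_l,\alpha_l)_{l\ge0}$ with $1<\mathbb E\alpha_0<\infty$. We may also assume that $\cG(x_{i(x)},j)$ and the position of $x$ in it converge jointly with them, to $\cG'$ and $y_0$. Put
\[
\tau_l=2^{-(\alpha_0+\dots+\alpha_{l-1})},\qquad\Phi_l=\Phi_{\tau_l,2^{-l}}.
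\]
Then $\cG_l$ is the image of $\cG_0$ under $(y,v)\mapsto(\Phi_l^{-1}y,2^lv)$. By the ergodic theorem, with positive probability
\begin{equation}\label{eq:theta}
\tau_l=2^{-\vartheta l+o(l)}\qquad\text{for some }\vartheta>1 .
\end{equation}
We show that this is impossible.

Let $O$ be the intersection of $H$ with the interior of $\Pi(\frac12,\frac12)$. We call $v$ a value at $y$ if $(y,v)$ belongs to the set under consideration. Each $\cG_l$, and also $\cG'$, has the following properties.
\begin{enumerate}
\item[(G1)] In the interior of $\Pi(1,1)$, the points that have a value are exactly those of $H$, and all values lie in $[-\kappa,\kappa]$.
\item[(G2)] For each value $v$ at $y\in O$ there is a backward curve $\gamma$, of $\Theta$-length $\eps$ and $\Xi$-length at most $\frac14$, such that all values at points $y'\in y\gamma(\sigma)W^\circ$ are at most $v+\df(y^{-1}y')$.
\end{enumerate}
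Here (G1) follows from Lemma~\ref{lem:slope}(ii). In (G2), $\gamma$ is a limit of the rays of Step 1. Indeed, by Lemma~\ref{lem:fill} the approximating points of the front satisfy $\ell(y^{-1}y')\ge-C$.

By the limit of \eqref{eq:hole}, the points of $O$ that have both a value at most $v$ and a value at least $v+2\eps_1$ form a porous set in each coset of $N_0$. So almost every point of $O$ has a single value. Let $u(y)$ be the least value at $y$. The function $u$ is lower semicontinuous. By (G2), it equals its essential lower limit everywhere, and
\begin{equation}\label{eq:closedcone}
u(y')\le u(y)+\df(y^{-1}y')\qquad\text{for }y'\in O\cap y\gamma(\sigma)W .
\end{equation}
We write $u_l$ for the function belonging to $\cG_l$, and $u=u_0$.

The set $\cG_0$ is obtained from $\cG'$ by moving $y_0$ to the origin and applying a dilation $D_{2^k}$. Since $\sum\mathcal N_i\le C|E_n|$, and a line contains at most $C$ points of $E_n$, we also have:
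\begin{enumerate}
\item[(G3)] The conditional law of $y_0$ given $\cG'$ is absolutely continuous on $H$.
\end{enumerate}
So the origin is a Lebesgue-generic point for any countable family of measurable objects constructed from $\cG'$. The objects used below are attached to basic open sets, and we use (G3) for them without further comment. Lebesgue's density theorem holds for the boxes $y\Pi(T,h)\cap H$ as $T,h\to0$, since their maximal operator is dominated by a composition of one-dimensional ones; see also \cite{Chr}.

Let $\fg_l$ be the subalgebra of those $Y\in H$ with $Yu_l=0$ on $O$, and let $\fg=\fg_0$. By Poincar\'e recurrence, there is a sequence $l\to\infty$ along which $\cG_l\to\cG_0$ and $\fg_l\to\fg$ in a Grassmannian. In Steps 4 and 5 we use only these $l$. By dimension, $\fg_l=\Phi_l^{-1}\fg$, and $\fg$ is unchanged if $O$ is replaced by a smaller neighbourhood of $0$. If $y_l\to y\in O$, then $\liminf u_l(y_l)\ge u(y)$, and $u_l(y_l)\to u(y)$ if $y$ has a single value.

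\emph{Step 4: $\fg$ is an ideal of $H$ containing $F_\Xi$.} By Lemma~\ref{lem:slope}(ii), the origin belongs to the set of points $y$ such that $u(y)$ is a value at every point of $yF_\Xi$. It is a density point of this set. Passing to the limit along $l$, we find that almost every point of $O$ belongs to it. Hence $F_\Xi\subset\fg$.

Put $\Lambda_r=\Phi_{r^\vartheta,r}$. Since $\Phi_l^{-1}\fg\to\fg$, \eqref{eq:theta} shows that all nonzero Pl\"ucker coordinates of $\fg$ have the same weight for $\Lambda_r$. So $\fg$ is $\Lambda_r$-invariant. Let $\fk$ be the largest ideal of $H$ contained in $\fg$, and let $\fk=Z_0\subset Z_1\subset\cdots$ be the upper central series of $H$ modulo $\fk$. These subspaces are $\Lambda_r$-invariant, and $\Phi_l^{-1}Z_i\to Z_i$ by dimension.

Suppose that $\fg\ne\fk$, and take the least $i$ with $\fg\cap Z_i\ne\fk$. Then $i\ge2$. Choose $\Lambda_r$-homogeneous vectors $Y\in(\fg\cap Z_i)\setminus\fk$ and $X\in H$, and $k\ge1$, such that $\ad_Y^kX\notin\fk$ and $\ad_Y^{k+1}X\in\fk$. For $r=2^{-l}$ and a small $\beta>0$, put
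\[
Y_l=r^{-\beta}\Lambda_rY,\qquad X_l=s_lr^{k\beta}\Lambda_rX .
\]
We can choose $s_l=r^{o(1)}$ so that, along a subsequence and for $1\le t\le2$,
\[
\Phi_l^{-1}\cj{tY_l}(X_l)=t^kZ+o(1)\pmod{\Phi_l^{-1}\fk},
\]
where $Z\in Z_{i-1}\setminus\fk$. In particular $Z\notin\fg$.

Take a rational $\vartheta'>\vartheta$ close to $\vartheta$. Let $A$ be the set of $y$ such that $u$ oscillates by at most $\varrho$ on $y\Pi(\varrho^{\vartheta'},\varrho)\cap H$, for all $\varrho\le\varrho_0$. By (G1) and \eqref{eq:theta}, $0\in A$ for some $\varrho_0$. Apply the density theorem first along the flow lines of $Y$, and then for boxes. It shows that $y\cdot tY_l\in A$ for all but a fraction $o(1)$ of the pairs $(y,t)\in\Phi_l(O)\times[1,2]$. Moreover $X_l\in\Pi(\varrho^{\vartheta'},\varrho)$ for some $\varrho=o(r)$. Since $u$ is invariant along $Y$, for these pairs
\[
u\big(y\,\cj{tY_l}(X_l)\big)-u(y)=u(y\cdot tY_l\cdot X_l)-u(y\cdot tY_l)=o(2^{-l}).
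\]
In the limit, $u(y\cdot t^kZ)=u(y)$ almost everywhere where both sides are defined. We may replace $Z$ by any small multiple, so $Z\in\fg$, a contradiction.

\emph{Step 5: $\fg=H$.} Suppose not, and let $\chi\ne0$ be a homomorphism $H\to\R$ that vanishes on $\fg$. Consider the polynomials
\[
P_b(t)=\chi\big(\Ad_{tX_a}(X_b-\tm(X_b)X_a)\big).
\]
They do not all vanish, because these vectors generate $H$. We have $P_a=0$, and $P_b(0)=0$ for $b\in\Xi$. If a horizontal curve with controls $w_b$ ends in $H$, then $\chi$ of its endpoint is $\int\sum_bP_b(\tm)w_b$ plus a function of its initial point.

For $y\in O$, select measurably a curve $\gamma$ as in (G2) for the value $u(y)$. We perturb the positive curve that runs along $y\gamma$ to $y$, keeping its initial point. There are two cases.
\begin{itemize}
\item If $P_b\ne0$ for some $b\in\Theta$, there are $b',b''\in\Theta$ and a subarc on which $\int(P_{b''}-P_{b'})(\tm)\,w_{b'}\ne0$. On this subarc, transfer the fraction $t$ of the control $w_{b'}$ to $w_{b''}$.
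\item Otherwise, insert a segment $tX_b$, with $b\in\Xi$, at a point where $P_b(\tm)\ne0$.
\end{itemize}
The new endpoint is $y\,c_y(t)$, where $c_y$ is a polynomial curve in $H$ with $c_y(0)=0$, and $\chi(c_y(t))$ is a nonzero multiple of $t$. By \eqref{eq:closedcone}, $u(y\,c_y(t))-u(y)$ is at most $0$ in the first case, and at most $Ct$ in the second.

The norm of $\chi\circ\Phi_l$ is $O(\tau_l)$ in the first case and $O(2^{-l}\tau_l)$ in the second. So, given a small $\beta>0$, there are $t_l\to0$ such that $\Phi_l^{-1}c_0(t_l)$ has Euclidean distance $\beta$ from $\fg_l$, while
\[
u(y\,c_y(t_l))\le u(y)+o(2^{-l}).
\]
The class of $c_y(t)$ modulo $\fg$ is described by the coordinates of the multivector $\fg\wedge c_y(t)$. These are polynomials in $t$, and $\Phi_l^{-1}$ acts on them diagonally. Their orders of vanishing and their coefficients are approximately continuous in $y$ at the origin. Hence, for all but a fraction $o(1)$ of the points $y\in\Phi_l(O)$,
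\[
\Phi_l^{-1}c_y(t_l)=\Phi_l^{-1}c_0(t_l)+o(1)\pmod{\fg_l}.
\]
In the limit we get $Y_\beta\perp\fg$ of norm $\beta$ with $u(yY_\beta)\le u(y)$ almost everywhere. Letting $\beta\to0$, we find a unit vector $Y\perp\fg$ such that $\varpi=-Yu$ is a nonnegative measure on $O$.

Let $Y_l\perp\fg_l$ be a unit vector congruent to $s_l\Phi_l^{-1}Y$ modulo $\fg_l$. Since $F_\Xi\subset\fg_l$, we have $Y_l\in N_0$, and therefore $|s_l|\le\|\Phi_lY_l\|\le\tau_l$. By Chebyshev's inequality and Borel--Cantelli over the dyadic shapes, the average of $\varpi$ on $\Phi_l(O)$ is at most $2^{o(l)}$. So the total variation of $Y_lu_l$ on $O$ is at most $2^{l+o(l)}\tau_l$. This tends to zero because $\vartheta>1$. A limit of the $Y_l$ then lies in $\fg$ and is orthogonal to it, which is absurd.

\emph{Step 6: conclusion.} We now have $u=0$ on $O$. By \eqref{eq:closedcone}, the curves of (G2) for the value $0$ contain no $\Xi$-letters, at all points near the origin. Fix a small $h$, and apply (G2) to the sets $y\gamma(\sigma)\Phi_{\tau,h}(U)$, where $\gamma(\sigma)$ has length $\tau$ and $U$ is a neighbourhood of the point $u_0$ of Step 1. We may choose the $F_\Xi$-component of $y$ freely. As in Step 2, the points that have a value at least $\kappa h$ therefore form a porous set in each slab $\xi N_0(F_\Xi\cap B(ch))$, with constants independent of $h$. By Lemma~\ref{lem:porous}, the points $y$ near the origin for which $y\Pi(h,h)$ contains such a point have measure at most $Ch^c$. By Borel--Cantelli, all values in $\Pi(2^{-l},2^{-l})$ lie in $[0,\kappa2^{-l})$ when $l$ is large.

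On the other hand, $\alpha_{l-1}\ge1$ for infinitely many $l$. For these $l$, the maximality in the definition of $T_j$ shows that the values of $\cG_0$ in $\Pi(2\tau_l,2^{-l})$ oscillate by at least $\kappa2^{-l}$. Since $2\tau_l\le2^{-l}$ for large $l$, this is a contradiction.
\end{proof}

\subsection{The recurrence argument}
We use the following case of a theorem of Leibman \cite{Lei}. Let a finitely generated nilpotent group act on a finite measure space, preserving the measure. Let $q(i)=g_1^{p_1(i)}\cdots g_k^{p_k(i)}$, where the $p_l$ are integer-valued polynomials with $p_l(0)=0$. Then every set $A$ of positive measure meets $A\cdot q(i)^{-1}$ in positive measure, for some $i\ge1$.

\begin{proof}[Proof of Theorem~\ref{thm:front}]
Proposition~\ref{prop:bounded} has two consequences for almost every $\omega$. First, every descending ray contains only finitely many letters of $\Xi$, by the argument at the start of Step 1. Second, $\omega$ is bounded on $\Delta\cap N_0$. Indeed, for $\omega\in\Omega_0$ and $y\in\Delta\cap N_0$, the line through $y$ meets the front at a point $yX_a^k$, and $k=\lambda(yX_a^k)$ is bounded. So, up to a null set, $\Omega$ is the union of the sets
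\[
Y_k=\{\omega:|\omega|\le k\text{ on }\Delta\cap N_0\},
\]
which have finite measure and are invariant under $\Delta\cap N_0$.

Call $\omega$ \emph{clean} if it has a descending ray from $0$ that uses only letters of $\Theta$. We claim that almost every clean $\omega$ satisfies
\begin{equation}\label{eq:clean}
\omega(X_a^{-i})=\omega(0)-i\qquad\text{for all }i\ge1 .
\end{equation}
This is obvious if $\Theta=\{a\}$. Otherwise fix $i$ and $j$, and let $A$ be the set of clean $\omega\in\Omega_j$ with $\omega(X_a^{-i})>j-i$. Let $\omega\in A$, and let $z$ be the point reached after $\tau$ steps of its ray, with $\tau$ large. By Lemma~\ref{lem:fill} in the group $F_\Theta$, there is a ball of radius $c\tau$ in $F_\Theta\cap N_0\cap B(C\tau)$ such that $z^{-1}yX_a^{-i}$ is a positive word for all its lattice points $y$. For these points $\omega(yX_a^{-i})\le j-i$, so $\omega\cdot y\notin A$. Thus $A$ is uniformly porous at all large scales along the orbits of $\Delta\cap F_\Theta\cap N_0$. By Lemma~\ref{lem:porous} and invariance, $\mu(A\cap Y_k)=0$ for all $k$. This proves the claim.

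It follows that for almost every $\omega$ there is a positive word $w$ such that
\[
\omega(w^{-1}X_a^{-i})=\omega(0)-\ell(w)-i\qquad\text{for all }i\ge0 .
\]
Fix $w$, $j$ and $k$, and let $A$ now be the set of those $\omega\in\Omega_j\cap Y_k$ that have this property and satisfy $\omega(X_a^{-1})\ge j$. The sequence
\[
q(i)=w^{-1}X_a^{-i}wX_a^i\in\Delta\cap N_0
\]
has polynomial Malcev coordinates that vanish at $i=0$. For $\omega\in A$ and $i\ge1$, we have
\[
\omega\big(q(i)X_a^{-1}\big)\le\omega(w^{-1}X_a^{-i})+\ell(w)+i-1=j-1,
\]
so $\omega\cdot q(i)\notin A$. By Leibman's theorem, $\mu(A)=0$. Therefore $\omega(X_a^{-1})=\omega(0)-1$ almost everywhere, and $m_j=\phi_\mu(X_a)=m$ for every $j$.
\end{proof}

\end{document}
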